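\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathbb H}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Batchelor's closed wake]{Batchelor's closed wake: a two-phase free boundary problem with distributed sources behind a bluff body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1956 Batchelor proposed that the steady flow past a bluff body has a closed wake, filled by an eddy of uniform vorticity and bounded by a vortex sheet. We prove that such flows exist behind every smooth symmetric body in the plane and behind every smooth body of revolution. The Bernoulli jump must be less than the dynamic pressure of the stream, and for each such jump the admissible vorticities form a bounded interval. We also prove that no such wake satisfying the Kutta condition lies behind a flat plate or a disc normal to the stream.
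\end{abstract}

\maketitle

\section{Introduction}

Let $K\subset\R^2$ be the closure of a smooth Jordan domain, symmetric with respect to the $x$-axis. Write $X=(x,y)$, $\Hh=\{y>0\}$ and $\Omega=\Hh\setminus K$. We call $\p\Omega$ the \emph{wall}. The curve $\p K$ crosses the axis at two points, at right angles, and we place the origin at the right-hand one. For $m\in\{0,1\}$ denote
$$\LL u:=\dv(y^{-m}\nabla u),\qquad q:=y^{-m}|\nabla u|,\qquad s:=\frac{y^{m+1}}{m+1}.$$
Given $h,\omega>0$, we study the two-phase problem
\begin{equation}\label{FB}
\begin{cases}
\LL u=0&\text{in }\Omega^+(u)=\{u>0\},\\
\LL u=\omega y^m&\text{in }\Omega^-(u)=\{u<0\},\\
q_+^2-q_-^2=h&\text{on }F(u)=\p\Omega^+(u)\cap\Omega,\\
u=0&\text{on }\p\Omega,\\
u/s\to1&\text{as }|X|\to\infty .
\end{cases}
\end{equation}
Here $q_\pm$ are the limits of $q$ from $\Omega^\pm(u)$.

The function $u$ is the stream function of a steady ideal flow with speed $q$ and unit velocity at infinity. The flow is planar if $m=0$. If $m=1$ it is the axisymmetric flow past the solid generated by $K$. The negative phase is an eddy, in which the vorticity has size $\omega y^m$. The free boundary is a vortex sheet, across which the pressure is continuous and the Bernoulli constant drops by $h/2$.

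Batchelor \cite{B1} showed that the vorticity of a steady eddy must have this form at large Reynolds number. In \cite{B2} he proposed \eqref{FB}, for both values of $m$, as the model of the wake of a bluff body, in place of the infinite stagnant wake of Helmholtz and Kirchhoff. Our purpose is to decide when the flows he described exist. We first make the notion precise.

\begin{defn}\label{def}
A function $u\in C(\overline\Omega)$ is a \emph{classical solution} of \eqref{FB} if:
\begin{itemize}
\item[a)] $\{u=0\}\cap\Omega=F(u)$ is a smooth, possibly disconnected, curve, $u$ changes sign across it, and $u$ is smooth up to it from each side;
\item[b)] \eqref{FB} holds pointwise, $q$ is bounded, and $\Omega^-(u)$ is bounded.
\end{itemize}
It is a \emph{Batchelor wake} if, in addition, $F(u)$ is a single arc joining a point $P\in\p K\cap\Hh$ to a point $Q$ of the positive $x$-axis.
\end{defn}

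Thus a wake consists of one eddy, attached to the rear of the body. Let $H=\max_Ky$ and $s_H=H^{m+1}/(m+1)$. Our main result is the following.

\begin{thm}\label{main}
There is a nonincreasing function $\omega^*:(0,1)\to(0,\infty)$, depending on $K$ and $m$, with
$$\omega^*(h)\ge\frac{2\sqrt{1-h}}{s_H},$$
and with the following properties.
\begin{itemize}
\item[(i)] If $h<1$ and $\omega<\omega^*(h)$, then a Batchelor wake exists.
\item[(ii)] If $h\ge1$, or if $h<1$ and $\omega>\omega^*(h)$, then none exists.
\end{itemize}
\end{thm}

No convexity or smallness is assumed. For example, the unit circle has a wake whenever $h+\omega^2/4<1$, and the unit sphere whenever $h+\omega^2/16<1$. The wakes have the cusped shape predicted in \cite{B2}. Let $d(X)=\dist(X,\p\Omega)$.

\begin{thm}\label{cusp}
Let $u$ be a Batchelor wake. Then $F(u)$ has finite length, and $\Omega^-(u)$ has a cusp at each end $X_0\in\{P,Q\}$, that is
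$$d(X)=o(|X-X_0|)\qquad\text{as }X\to X_0,\quad X\in\overline{\Omega^-(u)}.$$
Moreover $h<1$ and $1+|Q|\ge c\,(1-h)^{-1/(m+2)}$, with $c>0$ depending on $K$.
\end{thm}

The standard bluff body with a sharp edge is $K=\{0\}\times[-1,1]$, a flat plate if $m=0$ and a disc if $m=1$. Here the sheet is required to leave the edge tangentially. For this body the proposal fails.

\begin{thm}\label{plate}
Let $K=\{0\}\times[-1,1]$ and $h,\omega>0$. There is no Batchelor wake with $P=(0,1)$ and $F(u)\subset\{x>0\}$ which satisfies the Kutta condition, that is, such that $K\cup F(u)$ is a $C^{1,\gamma}$ curve near $P$ for some $\gamma>0$.
\end{thm}

We comment on earlier work. When $\omega=0$, \eqref{FB} becomes the one-phase problem of cusped cavities \cite{L}. Flows with $h,\omega>0$ have been computed numerically, for instance in \cite{ST,MST}, and a plate in a channel was studied numerically in \cite{T}. Elcrat and Zannetti \cite{EZ} found that closed \emph{hollow} wakes behind a normal plate cannot satisfy the Kutta condition. In the absence of a body, touching pairs of vortex patches ($h=0$) were constructed in \cite{CJS,HT}.

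The two-phase problem itself has been solved in bounded domains, with boundary data that keep the eddy away from the wall. See Acker \cite{A} for convex solutions, \cite{Pe} for variational solutions, and De Silva, Ferrari and Salsa \cite{DFS2,DFS3} for weak solutions obtained by Perron's method. This model is a main motivation for the regularity theory in \cite{CJK,DFS1,DFS4}, which we use. To our knowledge, the existence of a Batchelor wake was not known for any body.

Our results concern the inviscid problem, with $h$ and $\omega$ as parameters. We make no claim about the boundary layer conditions which should select them, or about the limit of Navier--Stokes flows. We also leave open the case $\omega=\omega^*(h)$.

The strategy is that of Perron's method, but three new difficulties appear. The energy is unbounded from below, the wake must close, and the free boundary must be one arc although it touches the wall. We minimize an energy in which the eddy is active only in a prescribed region, and we use calibrations to keep the free boundary off the edge of that region. We then shrink the region until one eddy is left. The energy and the non-degeneracy argument come from \cite{AC,ACF}. The passage to dimension $m+4$ is the one used for vortex rings and pairs in \cite{AF,Bu}.

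The paper is organized as follows. Section \ref{prelim} collects the tools, and Section \ref{reg} gives a regularity criterion. In Section \ref{min} we study the minimizers. In Section \ref{closed} we construct a solution with a bounded eddy, and in Section \ref{arc} we reduce its free boundary to one arc. Theorems \ref{main} and \ref{cusp} are proved in Section \ref{range}, and Theorem \ref{plate} in Section \ref{flat}. Constants $c,C>0$ may change from line to line, and their dependence is noted when it matters.

\section{Preliminaries}\label{prelim}

{\bf Notation.} We set $B_r^+=B_r\cap\Hh$, $d\nu=y^m\,dX$, and
$$D(u)=\{X\in\Omega:u(X)\le0\},\qquad\Phi(t)=h\chi_{\{t\le0\}}+2\omega t^- .$$
The function $\Phi$ is nonincreasing and upper semicontinuous. Functions on $\Omega$ are extended by zero to $K\cap\Hh$. For a disc $B\Subset\Omega$, we denote by $u_B$ the $\LL$-harmonic function in $B$ which equals $u$ on $\p B$. The dilation $u(\lambda X)/\lambda^{m+1}$ preserves the first three equations in \eqref{FB}, with $\omega$ replaced by $\lambda^{m+1}\omega$.

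We regard $\hat u:=u/s$ as a function of $Z=(x,Y)\in\R\times\R^{m+3}=\R^N$, where $y=|Y|$ and $N=m+4$. Then
\begin{equation}\label{lift}
\LL u=\frac{y}{m+1}\,\Delta\hat u .
\end{equation}
The axis $\{Y=0\}$ has zero capacity in $\R^N$. Hence it is removable for bounded subharmonic functions, and it can be ignored in the maximum principle.

Let $\mathcal V$ be the completion of $C_c^\infty(\Hh)$ in the norm $\|g\|^2=\int y^{-m}|\nabla g|^2$. Up to a constant factor, this is the Dirichlet integral of $\hat g$. Let $\mathcal V_0$ be the subspace of functions vanishing in $K$. If $g\in\mathcal V$ has bounded support, then
\begin{equation}\label{null}
\int y^{-m}\nabla s\cdot\nabla g=\int g_y=0 .
\end{equation}

Let $u_0$ be the flow without wake. Thus $\hat u_0$ is harmonic outside the smooth solid generated by $K$, vanishes on it, and tends to $1$ at infinity. For a bounded set $S\subset\Omega$, let $w_S\in\mathcal V_0$ solve $-\LL w_S=y^m\chi_S$ in $\Omega$. Then
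\begin{equation}\label{u0}
0<\hat u_0\le C|X|,\qquad1-\hat u_0\ge c\,(1+|X|)^{-m-2},\qquad 0\le u_0,\,w_S\le Cy^md .
\end{equation}
These are standard boundary estimates. For $w_S$ one uses odd reflection if $m=0$, and \eqref{lift} if $m=1$.

We use the following three known results. The first is the almost monotonicity formula of \cite{CJK,MP}, see also \cite[Proposition 3.1]{DFS2}.

\begin{prop}\label{AM}
Let $a>0$ be smooth in $\overline B_1\subset\R^2$. Let $u_1,u_2$ be continuous, with $0\le u_i\le\Lambda$, $u_1u_2=0$ and $\dv(a\nabla u_i)\ge-\Lambda$. Then
$$\int_{B_r(X)}|\nabla u_1|^2\int_{B_r(X)}|\nabla u_2|^2\le Cr^4\qquad\text{for }X\in B_{1/2},\ r\le r_0,$$
where $C$ and $r_0$ depend only on $\Lambda$, $\inf a$ and $\|a\|_{C^1}$.
\end{prop}

\begin{prop}[{\cite[Theorem 1.1]{DFS1}, \cite{DFS4}}]\label{flatness}
Let $u$ be a Lipschitz viscosity solution in $B_1$ of $\Delta u=f$ in each phase, and $(u_\nu^+)^2-(u_\nu^-)^2=1$ on $F(u)$. Assume that $f$ is bounded, and continuous in each phase. There is $\bar\delta>0$, depending on $\|f\|_\infty$ and $\mathrm{Lip}(u)$, such that if
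$$B_1\cap\{y\le-\bar\delta\}\subset\{u\le0\}\subset\{y\le\bar\delta\},$$
then $F(u)$ is $C^{1,\gamma}$ in $B_{1/2}$. If moreover $f$ is $C^{k,\gamma}$ up to $F(u)$ from each side, then $F(u)$ is locally $C^{k+2,\gamma'}$.
\end{prop}

\begin{lem}[{\cite[Lemma 2.2]{DFS2}}]\label{asym}
Let $G$ be open, with an exterior tangent disc at $X_0\in\p G\cap\Hh$. Let $n$ be the outer unit normal of the disc at $X_0$. Near $X_0$, let $u\ge0$ be Lipschitz, $\LL$-harmonic in $G$, and zero on $\p G$. Then $u=\alpha(X-X_0)\cdot n+o(|X-X_0|)$ in $\overline G$, for some $\alpha\ge0$.
\end{lem}

Next we record some properties of classical solutions.

\begin{lem}\label{basic}
Let $u$ be a classical solution.
\begin{itemize}
\item[(i)] $\hat u$ is bounded, $\hat u=1+O(|X|^{-m-2})$ at infinity, and $\Omega^+(u)$ is connected. Moreover $\LL u\ge\omega y^m\chi_{D(u)}$ in $\Omega$, and $u\le u_0$.
\item[(ii)] For every $\xi\in C_c^\infty(\Omega;\R^2)$,
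\begin{equation}\label{stat}
\int 2y^{-m}\nabla u\cdot D\xi\,\nabla u-|\nabla u|^2\dv(y^{-m}\xi)+\Phi(u)\dv(y^m\xi)=0 .
\end{equation}
\item[(iii)] For every nonnegative $\zeta\in C_c^\infty(\R^2)$,
\begin{equation}\label{flux}
\sqrt h\int_{F(u)}\zeta\,d\HH^1\le\int_{\Hh}u^+\LL\zeta .
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
(i) Since $|u_y|\le Cy^m$, the function $\hat u$ is bounded. It is harmonic outside a ball and tends to $1$, which gives the rate. By the maximum principle $\Omega^+(u)$ has no bounded component, so it is connected. The singular part of $\LL u$ is $(q_+-q_-)\HH^1|_{F(u)}\ge0$. In particular $\hat u-\hat u_0$ is subharmonic, so $u\le u_0$.

(ii) Integrate by parts in each phase. The terms on $F(u)$ add up to a multiple of $q_+^2-q_-^2-h$.

(iii) We have $\LL u^+\ge q_+\HH^1|_{F(u)}\ge\sqrt h\,\HH^1|_{F(u)}$ in $\Hh$. Test this with $\zeta\theta$, where $\theta=\min\{(s-\eta)^+/\eps,1\}$, and recall that $u^+\le Cs$. The positive part of $\LL\theta$ lies on $\{s=\eta\}$ and contributes at most $C\eta/\eps$. The term with $\nabla\zeta\cdot\nabla\theta$ is supported in $\{s<\eta+\eps\}$, where it is bounded by $C(\eta+\eps)/\eps$. Let $\eta\to0$, and then $\eps\to0$.
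\end{proof}

Taking for $\zeta$ a standard cut-off in \eqref{flux}, we obtain
\begin{align}
\HH^1(F(u)\cap B_r(X_0))&\le Cr\sup_{B_{2r}^+(X_0)}\hat u^+&&\text{if $X_0$ is on the axis},\label{len1}\\
\HH^1(F(u)\cap B_r(X_0))&\le Cy_0^{-m}\sup_{B_{2r}(X_0)}u^+&&\text{if }X_0=(x_0,y_0),\ 4r\le y_0,\label{len2}
\end{align}
where $C$ depends only on $h$. In particular $F(u)$ has finite length.

\section{A regularity criterion}\label{reg}

In this section we give conditions for being a classical solution. We will verify them both for minimizers and for monotone limits. Let $u\in C(\Omega)\cap H^1_{loc}(\Omega)$ satisfy $|u|\le C_1y^md$. The conditions are the following.
\begin{itemize}
\item[(a)] $\LL u\ge\omega y^m\chi_{D(u)}$ in $\Omega$, with equality in $\{u\ne0\}$.
\item[(b)] $\int_By^{-m}|\nabla(u-u_B)|^2\le C_0\,\nu(B\cap D(u))$ for every disc $B\Subset\Omega$.
\item[(c)] The identity \eqref{stat} holds.
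\item[(d)] $\sup_{B_r(X)}u\ge cr$ for $X\in F(u)$ and $r\le r_0$, with $c,r_0>0$ locally uniform in $\Omega$.
\end{itemize}

\begin{lem}\label{lip}
If (a) and (b) hold, then $q\le C$ in $\Omega\cap B_R$, where $C$ depends only on $C_0,C_1,\omega,R$.
\end{lem}

\begin{proof}
Fix $X_0=(x_0,y_0)$, let $\rho=d(X_0)/2$, and replace $u$ by $u(X_0+\rho\,\cdot)/(\rho y_0^m)$. This function is bounded in $B_1$. It satisfies (a) and (b) with a uniformly smooth and positive weight and with a bounded source. By (a), Proposition \ref{AM} applies to $u^\pm$. In view of the interior estimates in each phase, it suffices to show that $|u|\le Cr$ in $B_r(X_1)$ whenever $X_1\in B_{1/2}$ is a zero of $u$. Below, all discs are centered at $X_1$.

By (b) and the Poincar\'e inequality, the quadratic mean of $u-u_{B_r}$ over $B_r$ is at most $Cr$. Hence $|u_{B_r}-u_{B_{r/2}}|(X_1)\le Cr$. Summing over dyadic radii gives
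\begin{equation}\label{center}
|u_{B_r}(X_1)|\le Cr .
\end{equation}

Let $e(r)=r^{-1}\|\nabla u\|_{L^2(B_r)}$. We claim that $e(r/2)\le\max\{e(r)/2,C\}$ for $r\le r_0$. If not, we find a sequence of functions, centers and radii with $e(r)\to\infty$ and $e(r/2)>e(r)/2$. Consider the functions $u(X_1+r\,\cdot)/(re(r))$. By (b) and \eqref{center}, they differ by $o(1)$ in $H^1$ from solutions of homogeneous equations, which have bounded energy and tend to zero at the origin. So a subsequence converges in $H^1(B_{1/2})$ to a nonconstant solution of a homogeneous equation, vanishing at the origin. The limit changes sign. Therefore $\int_{B_r}|\nabla u^\pm|^2\ge cr^2e(r)^2$ for both signs, which contradicts Proposition \ref{AM}.

The Caccioppoli inequality for $u^\pm$ bounds $e(r_0)$, so $e(r)\le C$ for all $r\le r_0$. Together with (b) and \eqref{center}, this shows that the quadratic mean of $u$ over $B_r$ is at most $Cr$. The local maximum principle for $u^\pm$ gives $|u|\le Cr$ in $B_{r/2}$.
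\end{proof}

\begin{prop}\label{criterion}
Assume (a)--(d), that $D(u)$ is bounded, and that $\hat u\to1$ at infinity. Then $u$ is a classical solution.
\end{prop}

\begin{proof}
By (a) and the strong maximum principle, $u<0$ in the interior of $D(u)$. Hence the zero set of $u$ is $F(u)$. The speed is bounded by Lemma \ref{lip}, and because $\hat u$ is harmonic near infinity. It remains to study $u$ near a point $X_0\in F(u)$. After a dilation we may assume that $X_0$ has ordinate $1$.

\smallskip
\emph{Step 1. Blow-ups are homogeneous.} We follow Weiss \cite{W}. In discs centered at $X_0$ we have $y^{\pm m}=1+O(r)$. Use radial fields in \eqref{stat}, and multiply the equation by $u$. Since $u$ is Lipschitz, we get for a.e.\ $r$
\begin{align*}
2\int_{B_r}\Phi(u)&=r\int_{\p B_r}\big(2u_r^2-|\nabla u|^2+\Phi(u)\big)+O(r^3),\\
\int_{B_r}|\nabla u|^2&=\int_{\p B_r}uu_r+O(r^3),
\end{align*}
where $u_r$ is the radial derivative. Therefore the bounded function
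$$E(r)=r^{-2}\int_{B_r}\big(|\nabla u|^2-\Phi(u)\big)-r^{-3}\int_{\p B_r}u^2$$
satisfies $E'(r)=2r^{-2}\int_{\p B_r}(u_r-u/r)^2+O(1)$. It follows that, along a sequence $r_k\to0$, the functions $U_k=u(X_0+r_k\,\cdot)/r_k$ converge locally uniformly to a function $U$ which is homogeneous of degree one. The $U_k$ are subsolutions, so the convergence is also strong in $H^1_{loc}$.

\smallskip
\emph{Step 2. $U$ is a two-plane solution.} The function $U$ is harmonic in $\{U\ne0\}$. By homogeneity, each component of this set is a half-plane. By (d), $U^+\not\equiv0$. Thus, for a unit vector $n$ and $t=X\cdot n$,
$$U=\alpha t^+-\beta t^-,\qquad\alpha>0,\quad\beta\in\R .$$
If $\beta<0$, then $|\{U_k\le0\}\cap B_1|\to0$. By (b), $U$ would be harmonic, which is false. Hence $\beta\ge0$.

By (d), the curves $F(U_k)$ leave every compact subset of $\{t\ne0\}$. So, along a subsequence, $\chi_{\{U_k\le0\}}$ converges locally in $\{t<0\}$ to a constant $\chi\in\{0,1\}$, and $\chi=1$ if $\beta>0$. Passing to the limit in \eqref{stat} gives $\alpha^2=\beta^2+h\chi$. Since $\alpha>0$, we must have $\chi=1$, and
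\begin{equation}\label{twoplane}
\alpha^2-\beta^2=h .
\end{equation}

\smallskip
\emph{Step 3. Conclusion.} Suppose that a two-phase test function touches $u$ from below at $X_0$. Its blow-up $\alpha'(X\cdot n')^+-\beta'(X\cdot n')^-$ lies below $U$. If $\alpha'>0$, this forces $n'=n$, $\alpha'\le\alpha$ and $\beta'\ge\beta$. In any case $\alpha'^2-\beta'^2\le h$. Touching from above gives the opposite inequality in the same way.

Thus $u/(\sqrt h\,y^m)$ is a viscosity solution of the problem in Proposition \ref{flatness}. The right-hand side is a smooth function of $y,u,\nabla u$ in each phase. By Step 2, the flatness assumption holds at the scale $r_k$ for $k$ large. Hence $F(u)$ is $C^{1,\gamma}$ near $X_0$. It is smooth by the second part of Proposition \ref{flatness} and Schauder estimates. The free boundary condition holds pointwise by \eqref{twoplane}.
\end{proof}

\section{Minimizers with a confined eddy}\label{min}

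In this section $S\subset\Omega$ is a bounded open set and $M>0$. We define
$$J_S(u)=\|u-s\|^2-\int_S\Phi(u)\,d\nu,\qquad\mathcal K_M=\{u\in u_0+\mathcal V_0:\ u\ge-M\}.$$
Since $\Phi$ is bounded and upper semicontinuous on $[-M,\infty)$, the direct method gives a minimizer of $J_S$ in $\mathcal K_M$. Throughout the section, $u$ is such a minimizer. By \eqref{null}, for perturbations with bounded support we may replace $\|u-s\|^2$ by the local integral of $y^{-m}|\nabla u|^2$.

\begin{lem}\label{first}
The function $u$ is continuous, and satisfies (b) with $C_0=h+2\omega M$. It is $\LL$-harmonic in $\Omega\setminus\overline S$, and $\hat u=1+O(|X|^{-m-2})$ at infinity. Moreover:
\begin{itemize}
\item[(i)] $-\omega w_S\le u\le u_0$;
\item[(ii)] let $G\subset\Omega$ be open, and let $b\in H^1_{loc}(G)$ satisfy $\LL b\ge\omega y^m\chi_S$ in $G$ and $b\le0$ in $G\cap S$. If $u\ge b$ in $G$ outside a compact subset of $G$, then $u\ge b$ in $G$.
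\end{itemize}
\end{lem}

\begin{proof}
Comparison with $u_B$ gives
$$\int_By^{-m}|\nabla(u-u_B)|^2\le(h+2\omega M)\,\nu(B\cap S\cap D(u)).$$
This implies (b), interior H\"older continuity by Morrey's argument, and the equation outside $\overline S$. The function $1-\hat u$ has finite Dirichlet integral and is harmonic near infinity, which gives the decay. Comparison with $\min\{u,u_0\}$ gives $u\le u_0$.

For (ii), let $g=(b-u)^+\chi_G$. In $S$ we have $\Phi(u)-\Phi(u+g)=2\omega g$. Hence
$$0\le J_S(u+g)-J_S(u)=-\|g\|^2+2\int\big(y^{-m}\nabla b\cdot\nabla g+\omega y^m\chi_Sg\big)\le-\|g\|^2 .$$
The same computation applies to $b=-\omega w_S$, since then $g\in\mathcal V_0$ has bounded support. This completes (i).
\end{proof}

The next comparison lemma allows the barrier to have a free boundary. It is a calibration argument. For $\beta>0$, set $\alpha=\sqrt{h+\beta^2}$ and
$$p_\beta(t)=\begin{cases}\alpha t&\text{if }t\ge0,\\ \beta t+\omega t^2/2&\text{if }-\beta/\omega\le t\le0,\\-\beta^2/(2\omega)&\text{if }t\le-\beta/\omega .\end{cases}$$

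\begin{lem}\label{calib}
Let $G\Subset\Omega$ be open and $\ell\in C^\infty(\overline G)$, with $|\nabla\ell|\ge y^m$. Assume that
$$\inf_Gu>-\frac{\beta^2}{2\omega},\qquad u>p_\beta(\ell)\ \text{ on }\p G,\qquad\LL\ell\ge0\ \text{ in }A:=G\cap\{u<p_\beta(\ell)\}.$$
Then $u\ge p_\beta(\ell)$ in $G$.
\end{lem}

\begin{proof}
Let $\kappa=(\alpha^2-\Phi)^{1/2}$, so that $p_\beta'=\kappa(p_\beta)$, and let $\Psi$ be a primitive of $\kappa$. Set $v=p_\beta(\ell)$ in $A$, and $v=u$ elsewhere. By minimality, and since $\Phi(u)-\Phi(v)=\kappa(v)^2-\kappa(u)^2\ge0$,
$$\int_Ay^{-m}\big(|\nabla u|^2-|\nabla v|^2\big)\le\int_Ay^{-m}\big(\kappa(v)^2-\kappa(u)^2\big)|\nabla\ell|^2 .$$
In $A$ we have $\nabla v=\kappa(v)\nabla\ell$ a.e. Completing the squares, we obtain
\begin{align*}
\int_Ay^{-m}|\nabla u-\kappa(u)\nabla\ell|^2&\le2\int_Ay^{-m}\nabla\big(\Psi(v)-\Psi(u)\big)\cdot\nabla\ell\\
&=-2\int_A\big(\Psi(v)-\Psi(u)\big)\LL\ell\le0 .
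\end{align*}
The inverse $p_\beta^{-1}$ is Lipschitz on the range of $u$ in $G$. Thus $(\ell-p_\beta^{-1}(u))^+$ has zero gradient and compact support in $G$, so it vanishes.
\end{proof}

\begin{cor}\label{notouch}
Let $X_0=(x_0,y_0)\in\Omega$, let $n$ be a unit vector, and set $t=(X-X_0)\cdot n$. Assume that near $X_0$
$$u\ge y_0^m(\alpha_0t^+-\beta_0t^-)-o(|X-X_0|),$$
where $\alpha_0,\beta_0\ge0$ and $\alpha_0^2-\beta_0^2>h$. Then $u(X_0)>0$.
\end{cor}

\begin{proof}
Choose $\beta>\beta_0$ with $\alpha<\alpha_0$. In orthonormal coordinates $(\tau,t)$ centered at $X_0$, let
$$\ell_1=(1+5\eps)t+\eps\big(\tfrac14+2t^2-\tau^2\big).$$
In $B_1$ we have $\Delta\ell_1=2\eps$ and $\p_t\ell_1\ge1+\eps$. On $\p B_1\cap\{|t|\le1/16\}$ we have $\ell_1<t$. Hence, for $\eps$ small,
$$\alpha\ell_1^+-\beta\ell_1^-<\alpha_0t^+-\beta_0t^-\qquad\text{on }\p B_1 .$$
So, for $r$ small, Lemma \ref{calib} applies in $B_r$ to $\ell=y_0^mr\,\ell_1(\cdot/r)$. Since $\ell>0$ at the center, the conclusion follows.
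\end{proof}

We now show that an eddy does form at the rear of the body.

\begin{lem}\label{dead}
There is $\delta_0>0$, depending on $K$ and $h$, with the following property. If $\delta\le\delta_0$ and $\Omega\cap B_\delta\subset S$, then $u\le0$ in $\Omega\cap B_\delta$.
\end{lem}

\begin{proof}
We adapt \cite[Lemma 3.4]{AC}. Let $U=u^+(\delta\,\cdot)/\delta^{m+1}$. By \eqref{u0}, $U\le\eps s$ in $B_2^+$, with $\eps=C\delta$. The function $\varphi=2\eps s\,(1-|X|^{-m-2})^+$ is $\LL$-harmonic outside $B_1$, and $\varphi\ge U$ on $\p B_2\cap\Hh$. Replace $U$ by $\min\{U,\varphi\}$ in $B_2^+$, leaving $u^-$ unchanged. Minimality gives
\begin{align*}
I&:=\int_{B_1^+}y^{-m}|\nabla U|^2+hy^m\chi_{\{U>0\}}\\
&\le-2\int_{B_2^+\setminus B_1}y^{-m}\nabla\varphi\cdot\nabla(U-\varphi)^+\le C\eps\int_{\p B_1\cap\Hh}yU .
\end{align*}
By the divergence theorem for the field $yUX$, the last integral is at most
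$$\int_{B_1^+}y\,(3U+|\nabla U|)\le CI .$$
Hence $I=0$ if $\eps$ is small.
\end{proof}

For $\delta\le\delta_0$, we denote by $\mathcal A=\mathcal A(M,\delta)$ the class of classical solutions $v$ such that
$$\inf v>-M,\qquad v<0\ \text{ in }\Omega\cap B_\delta,\qquad\text{(b) holds with }C_0=h+2\omega M .$$
We always take $\delta_0$ so small that these sets $\Omega\cap B_\delta$ are connected.

\begin{prop}\label{classical}
Assume that $\Omega\cap B_\delta\subset S$, that $\inf u>-M$, and that $u>0$ on $\p S\cap\Omega$. Then $D(u)\subset S$ and $u\in\mathcal A$.
\end{prop}

\begin{proof}
By the maximum principle $u>0$ in $\Omega\setminus\overline S$, so $D(u)\subset S$. Thus, near each point of $D(u)$, the function $u$ minimizes $\int y^{-m}|\nabla u|^2-y^m\Phi(u)$, and the constraint $u\ge-M$ does not restrict small variations.

For $\zeta\ge0$ we have $\Phi(u-\eps\zeta)\ge\Phi(u)+2\omega\eps\zeta\chi_{D(u)}$. This gives the inequality in (a). Variations of both signs give the equality in $\{u\ne0\}$. Domain variations give (c). Condition (d) is \cite[Lemma 3.4]{AC}. Its proof is that of Lemma \ref{dead}, with an interior disc in place of $B_1^+$, and uses only competitors with the same negative part.

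The remaining assumptions of Proposition \ref{criterion} follow from Lemma \ref{first} and \eqref{u0}. Finally $u\le0$ in $\Omega\cap B_\delta$ by Lemma \ref{dead}, and the inequality is strict by (a).
\end{proof}

\section{The wake closes}\label{closed}

In this section we construct a first classical solution. Let $S_0$ be the component of $\Omega\cap\{y<H\}$ adjacent to the positive $x$-axis. It is the part of the strip which lies downstream of the body.

\begin{prop}\label{start}
Assume that $h+\omega^2s_H^2/4<1$. Then, for some $M$ and $\delta$, there is $u\in\mathcal A(M,\delta)$ with $D(u)\subset S_0$.
\end{prop}

\begin{proof}
Fix $M$ and $\beta$ such that
$$\omega^2s_H^2/4<2\omega M<\beta^2<1-h .$$
Write $p=p_\beta$, and note that $\alpha<1$. Let $S=S_0\cap\{x<x_1\}$, where $x_1$ will be chosen in Step 2, and let $u$ minimize $J_S$ in $\mathcal K_M$. We verify the assumptions of Proposition \ref{classical}.

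\smallskip
\emph{Step 1. The eddy stays below the top of the body.} Let $\ell=s-s_H-\eta$, with $\eta>0$. Near the wall we have $p(\ell)\le p(-\eta/2)<u$, by Lemma \ref{first}(i). Near infinity we have $p(\ell)\le\alpha s<u$. By Lemma \ref{calib}, $u\ge p(\ell)$ in $\Omega$. Letting $\eta\to0$, we find that $u\ge0$ in $\{y\ge H\}$.

In $\{y>H\}$ the function $u$ is $\LL$-harmonic, and $u-s\to0$ at infinity. In $\Omega\cap\{y<H\}$ we apply Lemma \ref{first}(ii) to $b=\frac\omega2s(s-s_H)-\eta$, which satisfies $\LL b=\omega y^m$. We conclude that $u$ lies above a parallel flow:
\begin{equation}\label{minorant}
u\ge s-s_H\ \text{ if }y\ge H,\qquad u\ge\tfrac\omega2s(s-s_H)\ \text{ if }y\le H .
\end{equation}
In particular $\inf u\ge-\omega s_H^2/8>-M$, and $u\ge-\beta s$. By \eqref{minorant}, Corollary \ref{notouch} applies on $\Omega\cap\{y=H\}$ with $\alpha_0=1$ and $\beta_0=\omega s_H/2$. Hence $u>0$ there.

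\smallskip
\emph{Step 2. The eddy does not reach the line $x=x_1$.} Choose $H'>H$ so large that $s':=s(H')$ satisfies $\alpha(s'+1)<s'-s_H$. Set
$$\eps=(H')^{-m-2},\qquad k=s'+1+\beta/\omega .$$
For $\Lambda$ large, let $x_1=\max_Kx+\Lambda+1$ and $t=(x-x_1)/\Lambda$. For $\eta>0$, define
$$\ell=s+\eps y^{m+2}-kt^4-\eta\qquad\text{in }G=\{|t|<1,\ \eta'<y<H'\},$$
where $\eta'>0$ is small depending on $\eta$. Clearly $\ell_y\ge y^m$.

We check that $u>p(\ell)$ on $\p G$. On the top side, $p(\ell)\le\alpha(s'+1)<u$ by \eqref{minorant}. On the lateral sides, $\ell\le-\beta/\omega$, so $p(\ell)<-M$. On the bottom side, $p(\ell)\le p(-\eta/2)<-\beta s\le u$.

Now consider a point where $u<p(\ell)$. There $\ell>-\beta/\omega$. If $\ell<0$, then $-\beta s<p(\ell)\le\beta\ell/2$. So $\ell\ge-2s$ in any case, and hence $kt^4\le3s+\eps y^{m+2}$. This gives $t^2\le Cy^m$, with $C$ independent of $\Lambda$ and $\eta$. Therefore, at such a point,
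$$\LL\ell=(m+2)\eps-\frac{12\,k\,t^2}{\Lambda^2y^m}\ge(m+2)\eps-\frac{C}{\Lambda^2}.$$
We fix $\Lambda$ so that this is positive. Lemma \ref{calib} gives $u\ge p(\ell)$ in $G$. Letting $\eta,\eta'\to0$, we get $u\ge\alpha s>0$ on $\{x=x_1,\ 0<y<H'\}$.

\smallskip
Thus $u>0$ on $\p S\cap\Omega$. Since $S\supset\Omega\cap B_\delta$ for $\delta$ small, Proposition \ref{classical} applies.
\end{proof}

\section{The free boundary is a single arc}\label{arc}

The solution in Proposition \ref{start} may have several eddies. In this section we remove all but one. If $u$ is a classical solution which is negative in $\Omega\cap B_\delta$, we denote by $W(u)$ the component of $\Omega^-(u)$ containing $\Omega\cap B_\delta$. The first lemma plays the role of the replacement step in Perron's method.

\begin{lem}\label{replace}
Let $u$ be a classical solution with parameters $h'\ge h$ and $\omega'\ge\omega$. Assume that $\inf u>-M$ and that $u<0$ in $\Omega\cap B_\delta$, where $\delta\le\delta_0$. Assume also that $(h',\omega')\ne(h,\omega)$ or $W(u)\ne\Omega^-(u)$. Then there is $\tilde u\in\mathcal A(M,\delta)$, with parameters $(h,\omega)$, such that
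$$\tilde u\ge u,\qquad D(\tilde u)\subset W(u).$$
\end{lem}

\begin{proof}
Write $W=W(u)$, and let $\tilde u$ minimize $J_W$ in $\mathcal K_M$. The difference $u-\tilde u$ tends to zero at the wall and at infinity. By Lemma \ref{basic}(i), we may apply Lemma \ref{first}(ii) with $b=u-\eta$. Hence $\tilde u\ge u$, and in particular $\inf\tilde u>-M$. By Proposition \ref{classical}, it suffices to show that $\tilde u(X_0)>0$ for every $X_0\in\p W\cap\Omega$.

Near $X_0$ we have, with $t$ the normal coordinate,
$$\tilde u\ge u=y_0^m(q_+t^+-q_-t^-)+o(|X-X_0|),\qquad q_+^2-q_-^2=h'.$$
If $h'>h$, then Corollary \ref{notouch} applies. So let $h'=h$. It is enough to improve one of the two slopes.

The function $\tilde u-u$ is nonnegative and $\LL$-harmonic in the connected set $\Omega^+(u)$. If it is positive there, then the Hopf lemma increases the slope $q_+$, and we are done.

Suppose instead that $\tilde u=u$ in $\Omega^+(u)$. Then $\tilde u=0$ on $F(u)$. In $\Omega\setminus\overline W$ the function $\tilde u$ is $\LL$-harmonic, and it is nonnegative by the maximum principle. So this open set contains no point of $F(u)$. Hence $W=\Omega^-(u)$, and therefore $\omega'>\omega$.

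Downward variations give $\LL\tilde u\ge\omega y^m\chi_{D(\tilde u)}$ in $W$, and $\tilde u=0$ on $\p W$. Thus $\tilde u<0$ in $W$, and $\LL\tilde u=\omega y^m$ there. Consequently $\tilde u-u$ is a nonnegative strict supersolution in $W$. The Hopf lemma now decreases the slope $q_-$.
\end{proof}

\begin{prop}\label{select}
If $u_1\in\mathcal A$, then there is $u\in\mathcal A$ such that $u\ge u_1$ and $\Omega^-(u)$ is connected.
\end{prop}

\begin{proof}
Suppose not. We use an ordering argument in the manner of \cite{BB}. Let
$$I(v)=\int_\Omega(u_0-v)\,e^{-|X|}\,dX,$$
which is finite and nonnegative on $\mathcal A$. Given $u_j\ge u_1$ in $\mathcal A$, the set
$$\mathcal A_j=\{v\in\mathcal A:\ v\ge u_j,\ D(v)\subset W(u_j)\}$$
is nonempty by Lemma \ref{replace}. Choose $u_{j+1}\in\mathcal A_j$ with $I(u_{j+1})\le\inf_{\mathcal A_j}I+1/j$. The sequence increases to a function $u$ with $u_1\le u\le u_0$, and
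\begin{equation}\label{nested}
D(u)=\bigcap_jD(u_j)=\bigcap_jW(u_j).
\end{equation}

We claim that $u\in\mathcal A$. By Lemma \ref{lip}, the $u_j$ converge locally uniformly. They are subsolutions, so they also converge strongly in $H^1_{loc}$. By \eqref{nested}, $\Phi(u_j)\to\Phi(u)$ pointwise. Hence (a), (b) and (c) pass to the limit.

To prove (d), let $X\in F(u)$ and $4r<d(X)$. For $j$ large, the set $\Omega^+(u_j)$ meets $B_{r/2}(X)$. By \eqref{nested}, $X\in W(u_j)$. Both sets are connected, and neither is contained in $B_r(X)$. Thus each circle $\p B_\rho(X)$ with $r/2<\rho<r$ meets $F(u_j)$, so that
$$\HH^1(F(u_j)\cap B_r(X))\ge r/2 .$$
By \eqref{len2}, $\sup_{B_{2r}(X)}u_j\ge cr$, and (d) follows. By Proposition \ref{criterion}, $u$ is a classical solution. It is nonpositive, hence negative, in $\Omega\cap B_\delta$. This proves the claim.

By assumption $\Omega^-(u)$ is disconnected. Let $\tilde u$ be given by Lemma \ref{replace}. Then $\tilde u\ge u$ and $\tilde u\not\equiv u$. By \eqref{nested}, $\tilde u\in\mathcal A_j$ for every $j$. Hence
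$$I(\tilde u)<I(u)\le I(u_{j+1})\le I(\tilde u)+1/j\qquad\text{for all }j,$$
a contradiction.
\end{proof}

\begin{cor}\label{wake}
Assume that $u_1\in\mathcal A$, and that $\overline{D(u_1)}$ does not meet the negative $x$-axis. Then there is a Batchelor wake $u\ge u_1$.
\end{cor}

\begin{proof}
Let $u$ be given by Proposition \ref{select}. Both of its phases are connected. Each component of $F(u)$ is a closed curve or a properly embedded line in the simply connected domain $\Omega$. So it divides $\Omega$ into two parts, with one phase in each. A second component would lie in one part and be adjacent to both phases. Hence $F(u)$ is connected.

Neither phase is relatively compact in $\Omega$, so $F(u)$ is not a closed curve. It has finite length, so its two ends converge to points of the wall. It separates $\Omega\cap B_\delta$ from infinity, so these points lie on opposite sides of the origin along the wall. One of them is on the positive $x$-axis. The other belongs to $\overline{D(u_1)}$, and therefore to $\p K\cap\Hh$.
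\end{proof}

\section{The cusps and the range of the parameters}\label{range}

We now prove the first two theorems.

\begin{proof}[Proof of Theorem \ref{cusp}]
The length of $F(u)$ is finite by \eqref{len1}.

\smallskip
\emph{The point $P$.} By Lemma \ref{asym}, $u=\alpha t+o(|X-P|)$ in $\overline{\Omega^+(u)}$, where $t=(X-P)\cdot n$ and $n$ is the outer normal to $K$. Since $F(u)$ issues from $P$, \eqref{len2} gives $\sup_{B_r(P)}u\ge cr$. Hence $\alpha>0$, and $t=o(|X-P|)$ on $F(u)$. For $\eps$ small, the cone $\{t>\eps|X-P|\}$ therefore misses $F(u)$ near $P$. It contains the points where $u\ge cr$. So, near $P$, it lies in $\Omega^+(u)$.

\smallskip
\emph{The point $Q$.} The function $\hat u^+$ is bounded and subharmonic near $Q$ in $\R^N$. Let $\alpha$ be the value at $Q$ of its upper semicontinuous representative. Then $\hat u^+(Q+r\,\cdot)\to\alpha$ in $L^1_{loc}$ as $r\to0$. Let $F_r=(F(u)-Q)/r$. We rescale \eqref{flux} and use dominated convergence, noting that $s\,\LL\zeta$ is bounded. For $0\le\zeta\in C_c^\infty(\R^2)$ we get
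\begin{equation}\label{limflux}
\limsup_{r\to0}\sqrt h\int_{F_r}\zeta\,d\HH^1\le\alpha\int_\Hh s\,\LL\zeta=\alpha\int_\R\zeta(x,0)\,dx .
\end{equation}

First take $\zeta$ supported in $\Hh$. It follows that the length of $F_r$ in any compact subset of $\Hh$ tends to zero. Since $F_r$ is an arc issuing from the origin, it leaves every such subset. So $F(u)$ is tangent at $Q$ to one of the two half-axes.

Next take $\zeta$ supported near a segment of that half-axis. The projection of $F_r$ covers the segment, so
$$\int_{F_r}\zeta\,d\HH^1\ge\int\zeta(x,0)\,dx-o(1).$$
By \eqref{limflux}, $\alpha\ge\sqrt h>0$. Hence, for $r$ small, any fixed compact connected subset of $\Hh$ with nonempty interior lies in the rescaled positive phase. This proves the cusp property at $Q$.

Finally $\sqrt h\le\alpha\le\hat u_0(Q)$, by Lemma \ref{basic}(i). The last assertions of the theorem follow from \eqref{u0}.
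\end{proof}

\begin{lem}\label{upper}
If a Batchelor wake exists, then $\omega\le C$, where $C$ depends only on $K$ and $h$.
\end{lem}

\begin{proof}
Let $r=\dist(0,F(u))$, and suppose that $r$ is small. Either $F(u)$ leaves $B_{2r}$, or it joins $P$ to $Q$ within $B_{2r}\setminus B_r$. In the second case $|P-Q|\ge r/2$, because $\p K$ is orthogonal to the axis. In both cases \eqref{len1} and \eqref{u0} give
$$r/2\le\HH^1(F(u)\cap B_{2r})\le Cr^2 .$$
Hence $\Omega^-(u)$ contains $S=\Omega\cap B_{r_0}$, for some $r_0>0$ depending only on $K$ and $h$.

By Lemma \ref{basic}(i) and the maximum principle, $\hat u\le\hat u_0-\omega\hat w_S$. Fix a point $Z$ of the axis upstream of $K$. There $\hat u(Z)\ge0$ and $\hat w_S(Z)>0$. Thus $\omega\le1/\hat w_S(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{cusp} there is no wake if $h\ge1$. For $h<1$, let $\omega^*(h)$ be the supremum of the values of $\omega$ for which a wake exists. By Proposition \ref{start} and Corollary \ref{wake}, $\omega^*(h)\ge2\sqrt{1-h}/s_H$. By Lemma \ref{upper}, $\omega^*(h)<\infty$.

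Let $u$ be a wake with parameters $(h',\omega')$. Let $h\le h'$ and $\omega\le\omega'$, with at least one strict inequality. For $M$ large and $\delta$ small, Lemma \ref{replace} gives $\tilde u\in\mathcal A(M,\delta)$ with parameters $(h,\omega)$ and $D(\tilde u)\subset\Omega^-(u)$. Corollary \ref{wake} then gives a wake with parameters $(h,\omega)$. This proves (i) and the monotonicity of $\omega^*$.
\end{proof}

\section{The flat plate and the disc}\label{flat}

In this section we prove Theorem \ref{plate}. Assume by contradiction that $u$ is a wake as in the statement, and write $D=\Omega^-(u)$ and $v=\hat u$. We will show that the plate would feel a positive drag, against d'Alembert's paradox.

Lemma \ref{basic}, except for the comparison with $u_0$, does not use the smoothness of $K$. Neither does the proof of the cusp property at $Q$. We also note that, on the zero set of $u$,
\begin{equation}\label{liftfb}
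q=\frac{y\,|\nabla v|}{m+1},\qquad\text{so that}\qquad|\nabla v^+|^2-|\nabla v^-|^2=\frac{(m+1)^2h}{y^2}\quad\text{on }F(u).
\end{equation}

\begin{lem}\label{mono}
We have $v_y\ge0$ in both phases.
\end{lem}

\begin{proof}
We use moving planes \cite{S} in $\R^N$. For exterior problems of this kind see \cite{R}. Let $\hat D\subset\R^N$ be the interior of the closed solid generated by $D$. In $\hat D$ we have $\Delta v=(m+1)\omega|Y|^{m-1}$, and outside its closure $\Delta v=0$. Define
$$\lambda=\sup\Big\{\frac{y+y'}2:\ 0<y'<y,\ (x,y)\in D,\ (x,y')\notin D\Big\},$$
with $\lambda=0$ if there is no such pair of points.

\smallskip
\emph{Step 1. Comparison.} Let $\mu\ge\lambda$ and $\mu>0$. Denote by $Z^\mu=(x,Y^\mu)$ the reflection of $Z$ in $\{Y_1=\mu\}$. If $Y_1>\mu$, then $|Y^\mu|<|Y|$ and $|Y|+|Y^\mu|\ge2\mu$. Since $D$ is open, the definition of $\lambda$ shows that the cap
$$E^-=\hat D\cap\{Y_1>\mu\}$$
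is reflected into $\hat D$. Consequently $v>0$ in the set
$$E^+=\{Y_1>\mu,\ Z^\mu\notin\overline{\hat D}\}.$$

Let $\psi(Z)=v(Z)-v(Z^\mu)$. This function is superharmonic in $E^-$, because $|Y|^{m-1}\le|Y^\mu|^{m-1}$. It is harmonic in $E^+$ and tends to zero at infinity. Its boundary values on both sets are nonnegative. Hence $\psi\ge0$ in $E^-\cup E^+$.

The set $E^+$ is connected. Indeed $\Omega^+(u)$ is connected, and each sphere $|Y|=y$ meets $\{Y_1<\mu\}$ in a connected set containing $-ye_1$. If $\psi$ vanished in $E^+$, then for $|x|$ large $v$ would be periodic in $Y_1$, and hence equal to $1$. By analyticity this is impossible. Thus $\psi>0$ in $E^+$.

If $\lambda=0$, all this holds for every $\mu>0$, and the lemma follows by differentiating $\psi$ on $\{Y_1=\mu\}$. So assume that $\lambda>0$, and take $\mu=\lambda$.

\smallskip
\emph{Step 2. The critical position.} Let $(x_k,y_k,y_k')\to(\bar x,\bar y,\bar y')$ be a maximizing sequence in the definition of $\lambda$.

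Suppose that $\bar y'=0$. Then $\bar y=2\lambda$, and $(\bar x,0)$ is $Q$ or lies to the right of $Q$. By the cusp property, $(\bar x,y')\notin\overline D$ for small $y'>0$. Replacing $y_k'$ by $y'$, we exceed $\lambda$. Hence $\bar y'>0$.

Suppose that $\bar x=0$. Then $\bar y\le1\le\bar y'$, so $\bar y=\bar y'=\lambda=1$. By the Kutta condition, the points of $\{x>0\}\setminus D$ near $P$ have ordinate larger than $1$. So $(y_k+y_k')/2>1$ for $k$ large, which is impossible. Hence $\bar x>0$.

By maximality, $(\bar x,\bar y)$ and $(\bar x,\bar y')$ both lie on $F(u)$. If they coincide, then the tangent to $F(u)$ at this point is vertical. Let $\bar Z=(\bar x,\bar ye_1)$, so that $\bar Z^\lambda=(\bar x,\bar y'e_1)$.

\smallskip
\emph{Step 3. The contradiction.} If $\bar y'<\bar y$, then $\bar Z\in\p E^+\cap\p E^-$ and $\psi(\bar Z)=0$. By Step 1 and the Hopf lemma,
$$|\nabla v^+|(\bar Z)>|\nabla v^+|(\bar Z^\lambda),\qquad|\nabla v^-|(\bar Z)\le|\nabla v^-|(\bar Z^\lambda).$$
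This contradicts \eqref{liftfb}, since $h/\bar y^2<h/\bar y'^2$.

If $\bar y'=\bar y$, let $n$ be the outer normal to $\hat D$ at $\bar Z$, which is orthogonal to $e_1$. From either side,
$$\psi\big(\bar Z+\tau(e_1\pm n)\big)=\pm2\tau^2\,\p_{Y_1}\p_nv(\bar Z)+O(\tau^3)\qquad\text{as }\tau\to0^+.$$
Serrin's corner lemma \cite[Lemma 1]{S} states that a positive harmonic function in a right-angled corner, vanishing at the vertex, cannot vanish there to order higher than two in a nontangential direction. Applied in $E^+$, it gives $\p_{Y_1}|\nabla v^+|(\bar Z)>0$. The inequality $\psi\ge0$ in $E^-$ gives $\p_{Y_1}|\nabla v^-|(\bar Z)\le0$. Thus $|\nabla v^+|^2-|\nabla v^-|^2$ increases with $y$ along $F(u)$ at this point. This again contradicts \eqref{liftfb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plate}]
For $0<y<1$, let $q_+(y)$ and $q_-(y)$ be the speeds on the front and on the back of the plate. By \eqref{liftfb},
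$$\frac{q_\pm(y)}y=\frac{|v_x(0^\mp,y)|}{m+1}.$$
Since $v=0$ on the plate, Lemma \ref{mono} shows that $q_+/y$ is nondecreasing and $q_-/y$ is nonincreasing. By the Kutta condition, both phases are $C^{1,\gamma}$ domains near $P$, and $u$ vanishes on their boundary. So $u$ is $C^1$ up to $P$ from each side, and $q_+^2(1)-q_-^2(1)=h$. Therefore
\begin{equation}\label{drag}
q_+^2(y)-q_-^2(y)\le hy^2\qquad\text{for }0<y<1 .
\end{equation}

On the other hand, \eqref{stat} with horizontal $\xi$ shows that the field
$$T=2y^{-m}u_x\nabla u-\big(y^{-m}|\nabla u|^2-y^m\Phi(u)\big)\,(1,0)$$
is divergence free in $\Omega$. It is bounded by $Cy^m$, and its vertical component tends to zero a.e.\ on the axis. At infinity
$$T=-y^m(1,0)+O(y^m|X|^{-m-2}),$$
so its flux through large half circles tends to zero. Its horizontal component is $y^mq_+^2$ on the front of the plate, and $y^m(q_-^2+h)$ on the back. By the divergence theorem and \eqref{drag},
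$$0=\int_0^1\big(q_+^2-q_-^2-h\big)\,y^m\,dy\le h\int_0^1(y^2-1)\,y^m\,dy<0 .$$
This contradiction concludes the proof.
\end{proof}

\end{document}
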